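\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem*{quest}{Question}

\newcommand{\Ad}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\tK}{\widetilde{K}}
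\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Xcal}{\mathcal{X}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{An embedding theorem for Albanese maps\\ of arithmetic ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every compact congruence ball quotient attached to the projective unitary group of a Hermitian form has a finite \'etale cover which embeds in its Albanese variety and has very ample cotangent bundle. We deduce this from a general statement about compact arithmetic locally symmetric spaces: finitely many Hecke translates of any nonconstant analytic map define an embedding of a suitable congruence quotient.
\end{abstract}

\section*{Introduction}

A compact quotient of the unit disc is a subvariety of its Jacobian, so its points are distinguished by the integrals of its holomorphic one-forms. This paper is concerned with the corresponding property for compact quotients of the unit ball $\BB^n\subset\CC^n$, where $n\geq 2$. Such a quotient may have no holomorphic one-forms at all. However, for a large class of arithmetic quotients, one-forms appear on finite covers, and Hecke correspondences then produce many more of them. We will see that there are eventually enough of them to separate all points, and even all tangent directions.

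Let $F\neq\QQ$ be a totally real number field, $E/F$ a totally imaginary quadratic extension, and $h$ a Hermitian form of rank $n+1$ over $E$. Assume that $h$ has signature $(n,1)$ at one real place of $F$ and is definite at the others. Write $\bG=\PU(h)$, and let $\Ad_f$ be the ring of finite adeles of $F$. For a compact open subgroup $K\subset\bG(\Ad_f)$, the congruence subgroup
\[
\Gamma=\bG(F)\cap K
\]
is a cocompact lattice in $\PU(n,1)$. Lattices commensurable with such a group are said to be of the simplest type. When $\Gamma$ is torsion-free, $X=\Gamma\backslash\BB^n$ is a smooth projective variety, and we may consider its Albanese map $X\to\Alb(X)$.

Kazhdan (\cite{Kazhdan}) and Shimura (\cite{Shimura}) proved that this map becomes nonconstant after passing to a finite cover. By the work of Clozel on products of holomorphic forms (\cite{Clozel}), it becomes generically finite on a further cover. Eyssidieux (\cite{Eyssidieux}) and Llosa Isenrich--Py (\cite{LP}) used the density of the commensurator to show that it even becomes an immersion. This last fact is an ingredient in the construction, in \cite{LP}, of subgroups of hyperbolic groups with exotic finiteness properties. These results all concern the differential of the Albanese map. To our knowledge, the global question has remained open.

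\begin{quest}
Does $X$ have a finite \'etale cover whose Albanese map is an embedding?
\end{quest}

The difficulty is that injectivity does not pass to covers. To separate two points one needs new forms. These live on a cover, and the cover has new pairs of points to be separated, namely those in a common fiber. For the canonical bundle, the analogous problem was solved analytically by Hwang--To (\cite{HT}) and Yeung (\cite{Yeung}). The case of one-forms is different: the ball has no square-integrable holomorphic one-forms for $n\geq2$, and the irregularity is negligible compared with the volume in an exhausting tower of Galois covers (\cite{Lueck}). We answer the question affirmatively.

\begin{thm1}[Theorem \ref{main-thm}]
Let $n\geq 2$ and $\Gamma=\bG(F)\cap K$ be as above. There is a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index such that $X'=\Gamma'\backslash\BB^n$ has the following properties.
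\begin{enumerate}
\item[\textup{(1)}] The Albanese map $X'\to\Alb(X')$ is a closed embedding.
\item[\textup{(2)}] The cotangent bundle of $X'$ is very ample.
\end{enumerate}
\end{thm1}

In (2), we mean that $\Ocal(1)$ is very ample on the bundle of lines in $TX'$. Thus, in every dimension, there are smooth subvarieties of abelian varieties which are uniformized by the ball. They are aspherical with hyperbolic fundamental group, and their tangent spaces at two distinct points, translated to the origin, meet only in zero.

The proof uses very little about one-forms. Consider more generally an irreducible symmetric space $M$ of noncompact type, and a cocompact congruence lattice $\Gamma\subset\bG(F)$ acting on it (see section \ref{sec-setting} for the precise setting). If $f\colon M\to Y$ is a $\Gamma$-invariant map and $S\subset\bG(F)$ is a finite set, we collect the Hecke translates of $f$ in the map
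\[
f_S\colon M\to Y^S,\qquad z\mapsto (f(sz))_{s\in S}.
\]

\begin{thm2}[Theorem \ref{thm-general}]
Let $f$ be a nonconstant $\Gamma$-invariant real-analytic map from $M$ to a real-analytic manifold $Y$. There are a finite set $S\subset\bG(F)$ and a torsion-free congruence lattice $\Gamma'$ such that $f_S$ induces an embedding $\Gamma'\backslash M\to Y^S$.
\end{thm2}

For instance, every closed real hyperbolic manifold of the simplest arithmetic type is commensurable with one which is embedded in a flat torus by its harmonic one-forms (Corollary \ref{cor-alb}).

The first step in the proof of Theorem 2 is to replace $f$ by finitely many translates, so that it becomes an immersion whose full group of symmetries is a congruence lattice $\Gamma_0$. We call such a map primitive. We then choose two primes $v,w$ of $F$, and let the level grow at both of them at the same rate. This gives subgroups $\Gamma(m)\subset\Gamma_0$ and finite sets $S_m\subset\bG(F)$, for $m\geq0$.

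\begin{thm3}[Theorem \ref{thm-tower}]
If $f$ is primitive, then $f_{S_m}$ induces an embedding of $\Gamma(m)\backslash M$ for all sufficiently large $m$.
\end{thm3}

To prove it, we work in the limit of the tower. The pairs of points which no translate of $f$ can distinguish form a closed Hecke-stable set, and we show that this set is the diagonal. The main point is a uniform statement for two nearby points of a fiber. A Hecke operator at one prime moves them apart by a bounded amount. The Hecke operators at the other prime preserve their relative position and have dense orbits, so they carry the pair to a region where $f$ separates it. Letting nearby orbits drift apart is a familiar device from Ratner's work on joinings (\cite{Ratner}), although no measure rigidity is needed here. Finally, part (2) of Theorem 1 comes from applying the same arguments to the projectivized tangent bundle of the ball.

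Both the compactness of the quotient and the congruence condition are used. We make no claim about noncompact quotients, or about covers of a given noncongruence quotient.

\section{Arithmetic quotients}\label{sec-setting}

\subsection{Groups and homogeneous spaces}

Let $F\subset\RR$ be a totally real number field and $\bG$ a connected adjoint semisimple $F$-group which is anisotropic over $F$. We assume that $G=\bG(\RR)$ is noncompact with simple Lie algebra, and that $\bG$ is compact at the other real places of $F$. Write $G^0$ for the identity component of $G$ and $M$ for its symmetric space. Let $\bA$ be the automorphism group of $\bG$. It is a linear algebraic $F$-group with identity component $\bG$, and $\bA(\RR)=\Aut(G^0)$ is the isometry group of $M$.

We treat two situations at the same time. In each of them we specify a space $D$ and a meaning of the word \emph{analytic}.
\begin{itemize}
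\item[(S)] $D=M$, and analytic means real-analytic.
\item[(P)] $G=\PU(n,1)$ with $n\geq2$, so that $M=\BB^n$. The space $D=\PP(T\BB^n)$ is the bundle of complex lines in $T\BB^n$, and analytic means holomorphic.
\end{itemize}
The target of an analytic map is always a real-analytic manifold in case (S) and a complex manifold in case (P). In both cases $D$ is simply connected, $G^0$ acts transitively on $D$, and $\bA(\RR)$ acts faithfully and properly. In case (P), each element of $\bA(\RR)$ acts holomorphically or antiholomorphically.

\begin{lemma}\label{lem-centralizer}
Let $\psi$ be a homeomorphism of $D$ commuting with $G^0$. In case \textup{(P)}, assume that $\psi$ is holomorphic or antiholomorphic. Then $\psi$ is the identity.
\end{lemma}

\begin{proof}
In case (S), the stabilizer in $G^0$ of a point $z$ fixes no other point, so $\psi(z)=z$. In case (P), the stabilizer of a line in $T_z\BB^n$ contains the geodesic symmetry at $z$, whose only fixed point in $\BB^n$ is $z$. Hence $\psi$ covers the identity of $\BB^n$, and in particular it is holomorphic. On each fiber it is an automorphism of $\PP^{n-1}$ commuting with $\PU(n)$, so it is the identity.
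\end{proof}

\subsection{Approximation}

Let $\tG\to\bG$ be the simply connected cover. The image of $\tG(\RR)$ is $G^0$. For a finite place $u$ of $F$, let $H_u\subset\bG(F_u)$ be the image of $\tG(F_u)$. We call $u$ \emph{isotropic} if every $F_u$-simple factor of $\bG$ is isotropic. Almost all finite places are isotropic. We use the following standard facts.
\begin{itemize}
\item (Real approximation, \cite[Theorem 7.7]{PR}.) The group $\bG(F)$ is dense in $G$.
\item (Strong approximation, \cite[Theorem 7.12]{PR}.) If $u$ is a finite or infinite place such that $\tG(F_u)$ is noncompact, then $\tG(F)$ is dense in the group of adelic points of $\tG$ away from $u$.
\item (\cite{Tits}, \cite[\S7.2]{PR}.) If $u$ is isotropic, then $H_u$ is a finite product of noncompact simple groups. It is compactly generated, open and normal in $\bA(F_u)$, and Zariski dense in $\bG$.
\end{itemize}

\begin{lemma}\label{lem-compact-normal}
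If $u$ is isotropic, a compact subgroup $N\subset\bA(F_u)$ normalized by $H_u$ is trivial.
\end{lemma}

\begin{proof}
The group $N\cap H_u$ is compact and normal in $H_u$, hence trivial. It contains all commutators of elements of $N$ and $H_u$. So each element of $N$ is an automorphism of $\bG$ fixing a Zariski dense subgroup pointwise.
\end{proof}

\subsection{Congruence lattices}

A \emph{congruence lattice} is a subgroup $\Gamma\subset\bG(F)$ which contains, with finite index, the image of $\tG(F)\cap\tK$ for some compact open subgroup $\tK\subset\tG(\Ad_f)$. Such a group is a cocompact lattice in $G$. It is finitely generated, and Zariski dense by Borel's density theorem. Congruence lattices are stable under finite intersections and under conjugation by $\bG(F)$.

We call $\Gamma$ an \emph{adjoint} congruence lattice if $\Gamma=\bG(F)\cap K$ for a compact open subgroup $K\subset\bG(\Ad_f)$. Every congruence lattice contains a torsion-free one, and the same holds for adjoint congruence lattices.

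\subsection{One-forms on ball quotients}\label{sec-ball}

In this subsection, let $\bG=\PU(h)$ be as in the introduction, with $n\geq2$. Every finite place is isotropic, because Hermitian forms of rank at least three over nonarchimedean local fields are isotropic. We need the existence of one-forms in the following slightly refined form.

\begin{proposition}\label{prop-forms}
There is a nonzero holomorphic one-form on $\BB^n$ which is invariant under an adjoint congruence lattice.
\end{proposition}

\begin{proof}
Let $\bU$ be the unitary group of $h$ and $\bZ$ its center, the norm one torus of $E/F$. Consider the representation
\[
\varinjlim_L H^1\big(\bU(F)\backslash(\BB^n\times\bU(\Ad_f)/L),\CC\big)
\]
of $\bU(\Ad_f)$, where $L$ runs through the compact open subgroups. By \cite[Proposition 4.13]{Liu}, it is a direct sum of adelic oscillator representations, and every character of $\bZ(F)\backslash\bZ(\Ad_f)$ is the central character of one of them. We use only the trivial character: there is a nonzero class fixed by $L\bZ(\Ad_f)$ for some $L$. After a translation and possibly a complex conjugation, Hodge theory gives a nonzero holomorphic one-form $\alpha$ on $\BB^n$ which is invariant under $\bU(F)\cap L\bZ(\Ad_f)$.

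Since $\bZ$ is connected, the image $K$ of $L$ in $\bG(\Ad_f)$ is open, by Lang's theorem. An element $\gamma\in\bG(F)\cap K$ lifts to $\bU$ at every finite place. It also lifts at every real place, because the real forms of $\bG$ which occur are connected. The group $H^1(F,\bZ)=F^\times/N_{E/F}E^\times$ satisfies the Hasse principle, so $\gamma$ lifts to $\bU(F)$. Any lift lies in $L\bZ(\Ad_f)$, hence $\gamma$ fixes $\alpha$.
\end{proof}

\section{Hecke translates of a map}

We return to the general setting. Let $\Gamma$ be a congruence lattice and $f\colon D\to Y$ a $\Gamma$-invariant analytic map. For a finite set $S\subset\bG(F)$, put
\[
f_S\colon D\to Y^S,\qquad z\mapsto(f(sz))_{s\in S}.
\]
This map is invariant under the congruence lattice $\bigcap_{s\in S}s^{-1}\Gamma s$. Up to repeated coordinates, we have $(f_S)_{S'}=f_{SS'}$. We say that $f$ is \emph{nondegenerate} if it is nonconstant in case (S), and if it is an immersion at some point in case (P).

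\subsection{Immersions}

For Albanese maps, the following lemma is the immersion theorem of \cite{Eyssidieux} and \cite{LP}.

\begin{lemma}\label{lem-immersion}
If $f$ is nondegenerate, there is a finite set $S\subset\bG(F)$ containing $1$ such that $f_S$ is an immersion.
\end{lemma}

\begin{proof}
For $z\in D$, let $N_z\subset T_zD$ be the intersection of the kernels of $d(f\circ s)_z$ for $s\in\bG(F)$. By real approximation, we get the same subspace if $s$ runs through $G$. Thus the spaces $N_z$ form a $G$-invariant subbundle $N$ of $TD$. In case (P), it vanishes at one point, hence everywhere. In case (S), the isotropy representation is irreducible and $f$ is nonconstant, so again $N=0$.

For $s\in\bG(F)$, let $S(s)$ be a set of representatives of the finite set $\Gamma\backslash\Gamma s\Gamma$. If $S$ is a finite union of sets $S(s)$, then $\Gamma$ permutes the maps $f\circ t$ for $t\in S$. Therefore the locus where $f_S$ is not an immersion is the preimage of a closed subset of $\Gamma\backslash D$. These closed subsets decrease as $S$ grows, and their intersection is empty since $N=0$. By compactness, one of them is empty.
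\end{proof}

\subsection{The group of symmetries}

If $f$ is an immersion, let $\Phi(f)$ be the group of homeomorphisms $\varphi$ of $D$ such that $f\circ\varphi=f$. Since $f$ is locally an embedding, these homeomorphisms are analytic. Clearly
\begin{equation}\label{eq-Phi}
\Phi(f_S)=\bigcap_{s\in S}s^{-1}\Phi(f)s.
\end{equation}

\begin{lemma}\label{lem-free}
If $f$ is an immersion, then $\Phi(f)$ acts freely on $D$ and contains $\Gamma$ with finite index.
\end{lemma}

\begin{proof}
If $\varphi\in\Phi(f)$ fixes $z$, then it is the identity near $z$ because $f$ is locally injective. By analyticity it is the identity. Hence $\varphi\mapsto\varphi(z)$ injects $\Gamma\backslash\Phi(f)$ into a fiber of the immersion $\Gamma\backslash D\to Y$. This fiber is finite by compactness.
\end{proof}

\begin{definition}
An analytic immersion $f\colon D\to Y$ is primitive if $\Phi(f)$ is a congruence lattice. In particular, $\Phi(f)$ is then contained in $\bG(F)$.
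\end{definition}

If $f$ is primitive, then $\Phi(f)$ is torsion-free, because every element of finite order of $G$ has a fixed point in $D$.

\begin{proposition}\label{prop-primitive}
If $f$ is nondegenerate, there is a finite set $S\subset\bG(F)$ containing $1$ such that $f_S$ is primitive. If every finite place is isotropic, one can arrange in addition that $\Phi(f_S)$ is contained in a given adjoint congruence lattice.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-immersion}, we may assume that $f$ is an immersion. We shrink $\Phi(f)$ in two steps.

\emph{Step 1: reduction to the case $\Phi(f)\subset\bA(F)$.} Let $\varphi_1,\dots,\varphi_r$ be representatives of $\Gamma\backslash\Phi(f)$. Call a coset $\Gamma\varphi$ persistent if it meets $s^{-1}\Phi(f)s$ for every $s\in\bG(F)$. By \eqref{eq-Phi}, there is a finite set $S$ containing $1$ such that $\Phi(f_S)$ meets only persistent cosets. It is therefore enough to show that a persistent coset $\Gamma\varphi$ lies in $\bA(F)$.

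For each $s\in\bG(F)$, there are $\gamma,\gamma'\in\Gamma$ and an index $j(s)$ with $s\gamma\varphi s^{-1}=\gamma'\varphi_{j(s)}$. Hence
\[
\varphi s^{-1}\varphi_{j(s)}^{-1}\in\bG(F).
\]
If $j(s)=j(t)$, we deduce that $\varphi s^{-1}t\varphi^{-1}\in\bG(F)$. So the subgroup
\[
C=\{c\in\bG(F)\mid\varphi c\varphi^{-1}\in\bG(F)\}
\]
has index at most $r$ in $\bG(F)$. By real approximation, its closure in $G$ contains $G^0$. The action of $G$ on $D$ is faithful and proper, so $G$ is a closed subgroup of the homeomorphism group of $D$ for the compact-open topology. It follows that conjugation by $\varphi$ defines a continuous injective homomorphism $G^0\to G^0$, which is necessarily an automorphism $\beta\in\bA(\RR)$. The homeomorphism $\beta^{-1}\varphi$ commutes with $G^0$, so $\varphi=\beta$ by Lemma \ref{lem-centralizer}. Finally, $\beta$ maps the Zariski dense subset $C\subset\bG(F)$ into $\bG(F)$, so it is defined over $F$.

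\emph{Step 2.} We now assume that $\Phi=\Phi(f)$ lies in $\bA(F)$. Let $\Sigma$ be a nonempty finite set of isotropic places, and let $U$ be an open subgroup of $\prod_{u\in\Sigma}\bG(F_u)$. It is also open in $\prod_{u\in\Sigma}\bA(F_u)$. The closure $\overline\Phi$ of $\Phi$ in the latter group is compact, because $\Phi$ contains $\Gamma$ with finite index. The compact group
\[
\bigcap_{s\in\bG(F)}s^{-1}\overline\Phi s
\]
is normalized by the closure of $\bG(F)$, which contains $\prod_{u\in\Sigma}H_u$ by strong approximation. By Lemma \ref{lem-compact-normal} its projection to each factor is trivial, so it is trivial. By compactness, some finite subintersection is contained in $U$. Thus $\Phi(f_S)\subset U$ for a finite set $S$ containing $1$. In particular $\Phi(f_S)\subset\bG(F)$, and $f_S$ is primitive by Lemma \ref{lem-free}.

For the last assertion, we may assume that $f$ is already primitive. Let $\bG(F)\cap K$ be the given lattice. Since $\Phi$ is finitely generated, for a large finite set $\Sigma$ of finite places we have $K=K_\Sigma\times K^\Sigma$ and $\Phi\subset K^\Sigma$. Here the subscript and the superscript indicate the components in $\Sigma$ and outside $\Sigma$. It remains to apply Step 2 with $U=K_\Sigma$.
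\end{proof}

\subsection{The double locus}

\begin{lemma}\label{lem-double}
Let $f$ be primitive and put $X_0=\Phi(f)\backslash D$. There is a closed subset $Z\subset X_0$ of measure zero with the following property: if $x\in X_0\setminus Z$ and $y\in X_0$ satisfy $f(x)=f(y)$, then $x=y$.
\end{lemma}

\begin{proof}
Let $W\subset X_0\times X_0$ be the compact set defined by $f(x)=f(y)$, with projections $p_1,p_2$. Since $f$ is an analytic immersion, $p_1$ identifies a neighborhood of any point of $W$ with the zero set of finitely many analytic functions on a connected open subset of $X_0$. Such a zero set is either the whole open set or has measure zero. Let $W_1\subset W$ be the set of points where the first case occurs. It is open and closed in $W$, and it is a compact manifold of the same dimension as $X_0$. Both projections $W_1\to X_0$ are local diffeomorphisms, hence covering maps.

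Let $\pi\colon D\to X_0$ be the universal covering. Every connected component of $W_1$ is then the image of $(\pi,\pi\circ\varphi)$ for a homeomorphism $\varphi$ of $D$. We have $f\circ\varphi=f$, so $\varphi\in\Phi(f)$ and $\pi\circ\varphi=\pi$. This shows that $W_1$ is the diagonal. The set $Z=p_1(W\setminus W_1)$ has the required properties.
\end{proof}

\section{The tower at two primes}

\subsection{Construction}\label{sec-tower}

Let $\Gamma_0$ be a torsion-free congruence lattice. Choose a compact open subgroup $\tK\subset\tG(\Ad_f)$ such that $\Gamma_0$ contains the image of $\tG(F)\cap\tK$. The group $\Gamma_0$ acts on $\tG$ by conjugation, and $\tK$ has finitely many conjugates. Replacing $\tK$ by their intersection, we may assume that it is normalized by $\Gamma_0$.

Choose a finite extension $F'/F$ which splits $\bG$, and over which a finite set of generators of $\Gamma_0$ lifts to $\tG$. By Chebotarev's theorem, we can find two distinct finite places $v,w$ of $F$ which split completely in $F'$, and such that the following conditions hold for $u\in\{v,w\}$:
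\begin{itemize}
\item $\tK$ is the product of $\tG(\Ocal_u)$ and of a subgroup away from $u$,
\item $\tG(\Ocal_u)$ contains the center of $\tG(F_u)$ and the chosen lifts of the generators.
\end{itemize}
Indeed, for a fixed integral model of $\tG$, these conditions exclude only finitely many places. Let $K_u\subset H_u$ be the image of $\tG(\Ocal_u)$, and set
\[
H=H_v\times H_w,\qquad K_0=K_v\times K_w.
\]
Then $K_0$ is compact and open in $H$, and $\Gamma_0\subset K_0$. Let $\Lambda_1\subset\bG(F)$ be the image of $\tG(F)\cap\tK^{v,w}$, and put $\Lambda=\Gamma_0\Lambda_1$. This is a subgroup of $\bG(F)$ whose image at $v$ and $w$ lies in $H$. By our choices $\Lambda_1\cap K_0\subset\Gamma_0$, so
\begin{equation}\label{eq-Lambda}
\Lambda\cap K_0=\Gamma_0.
\end{equation}
Strong approximation, applied to the noncompact real place, to $w$ and to $v$ in turn, shows that $\Lambda_1$ is dense in each of the groups
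\begin{equation}\label{eq-dense}
H_v\times H_w,\qquad G^0\times H_v,\qquad G^0\times H_w.
\end{equation}
In particular $H=\Lambda K_0$, and $\Gamma_0$ is dense in $K_0$. Define
\[
\Xcal=\Lambda\backslash(D\times H)=\Gamma_0\backslash(D\times K_0).
\]
It is a compact metrizable space, on which $H$ acts continuously on the right. We write $[z,g]$ for the class of $(z,g)$.

For $u\in\{v,w\}$, fix a compact generating set $T_u$ of $H_u$ which contains $1$ and satisfies $T_u=T_u^{-1}=K_uT_uK_u$. Let $T_u^m$ be the set of products of $m$ elements of $T_u$, with the convention $T_u^0=K_u$. Put
\[
K_u(m)=\bigcap_{g\in T_u^m}gK_ug^{-1},\qquad K(m)=K_v(m)\times K_w(m),\qquad T^m=T_v^m\times T_w^m.
\]
The groups $K(m)$ form a decreasing sequence of open subgroups of $K_0$. By Lemma \ref{lem-compact-normal},
\begin{equation}\label{eq-core}
\bigcap_{m\geq0}K(m)=\bigcap_{g\in H}gK_0g^{-1}=\{1\}.
\end{equation}
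The group $\Gamma(m)=\Gamma_0\cap K(m)$ is a congruence lattice, and $z\mapsto[z,1]$ identifies $\Gamma(m)\backslash D$ with $\Xcal/K(m)$. Finally, for each of the finitely many cosets $gK_0\subset T^m$, choose $\lambda\in\Lambda$ with $\lambda g\in K_0$, taking $\lambda=1$ for the trivial coset. Let $S_m$ be the set of these elements. Note that all these objects are constructed from $\Gamma_0$, without reference to any map.

\begin{lemma}\label{lem-minimal}
Let $u\in\{v,w\}$ and let $U\subset\Xcal$ be a nonempty open set. There is an integer $m$ such that $xT_u^m$ meets $U$ for every $x\in\Xcal$.
\end{lemma}

\begin{proof}
Say $u=w$. The preimage in $D\times H_v\times H_w$ of an $H_w$-orbit has the form $O\times H_w$, where $O$ is a $\Lambda$-orbit in $D\times H_v$. It is dense by \eqref{eq-dense}, since $G^0\times H_v$ acts transitively on $D\times H_v$. Hence the open sets $Ug^{-1}$, for $g\in H_w$, cover $\Xcal$. Finitely many of them suffice, and the corresponding elements $g$ lie in some $T_w^m$.
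\end{proof}

\subsection{Nearby points of a fiber}

For the rest of this section, let $f\colon D\to Y$ be primitive with $\Phi(f)=\Gamma_0$. We view $f$ as a continuous $K_0$-invariant map on $\Xcal$, by setting $f([z,k])=f(z)$ for $k\in K_0$. Thus
\begin{equation}\label{eq-translate}
f([z,1]g)=f(\lambda z)\qquad\text{if $\lambda\in\Lambda$, $g\in H$ and $\lambda g\in K_0$.}
\end{equation}

\begin{lemma}\label{lem-open}
For $t\in H\setminus K_0$, the open set $U_t=\{x\in\Xcal\mid f(xt)\neq f(x)\}$ is nonempty. It depends only on the coset $tK_0$.
\end{lemma}

\begin{proof}
The second assertion is clear. Choose $\lambda\in\Lambda$ with $\lambda t\in K_0$. If $U_t$ were empty, then \eqref{eq-translate} would give $f\circ\lambda=f$. This means that $\lambda\in\Gamma_0\subset K_0$, so $t\in K_0$, a contradiction.
\end{proof}

The next proposition is the reason for using two primes. It says that the translates of $f$ which become available at level $d+1$ already separate all the new pairs of points created at that level.

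\begin{proposition}\label{prop-key}
There is an integer $m_0$ with the following property. For all $d\geq m_0$, all $x\in\Xcal$ and all $\kappa\in K(d)\setminus K(d+1)$, there exists $g\in T^{d+1}$ such that
\[
f(x\kappa g)\neq f(xg).
\]
\end{proposition}

\begin{proof}
The set $T_v^2\setminus K_v$ is a finite union of cosets $tK_v$, and similarly at $w$. By Lemmas \ref{lem-minimal} and \ref{lem-open}, there is an integer $m_0$ such that, for every $x\in\Xcal$,
\begin{itemize}
\item $xT_w^{m_0}$ meets $U_t$ for every $t\in T_v^2\setminus K_v$,
\item $xT_v^{m_0}$ meets $U_t$ for every $t\in T_w^2\setminus K_w$.
\end{itemize}
Let $d$, $x$ and $\kappa=(\kappa_v,\kappa_w)$ be as in the statement. By symmetry, we may assume that $\kappa_v\notin K_v(d+1)$. Choose $g_v\in T_v^{d+1}$ such that
\[
t=g_v^{-1}\kappa_vg_v\notin K_v.
\]
Write $g_v=ab$ with $a\in T_v^d$ and $b\in T_v$. As $\kappa_v\in K_v(d)$, we have $a^{-1}\kappa_va\in K_v$, and therefore $t\in b^{-1}K_vb\subset T_v^2$. By the choice of $m_0$, there is $g_w\in T_w^{m_0}$ with $xg_vg_w\in U_t$.

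Put $g=g_vg_w\in T^{d+1}$. Since $d\geq m_0$ and $\kappa_w\in K_w(d)$, the element $k=g_w^{-1}\kappa_wg_w$ lies in $K_w$. The groups $H_v$ and $H_w$ commute, so $\kappa g=gtk$. We conclude that
\[
f(x\kappa g)=f(xgtk)=f(xgt)\neq f(xg).\qedhere
\]
\end{proof}

\subsection{Separation at infinite level}

For $m\geq0$, consider the closed sets
\[
R_m=\{(x,y)\in\Xcal\times\Xcal\mid f(xg)=f(yg)\ \text{for all}\ g\in T^m\},\qquad R=\bigcap_{m\geq0}R_m.
\]
The set $R$ is stable under the diagonal action of $H$. Fix $m_0$ as in Proposition \ref{prop-key}, and put
\[
\Delta=\{(x,y)\in\Xcal\times\Xcal\mid y\in xK(m_0)\}\subset R_0.
\]

\begin{lemma}\label{lem-Delta}
The set $\Delta$ is open in $R_0$. Moreover, if $m\geq m_0$ and $(x,y)\in R_m\cap\Delta$, then $y\in xK(m)$.
\end{lemma}

\begin{proof}
The map induced by $f$ on the manifold $\Xcal/K(m_0)=\Gamma(m_0)\backslash D$ is an immersion, hence locally injective. This proves the first assertion. For the second, write $y=x\kappa$ with $\kappa\in K(m_0)$. If $\kappa\notin K(m)$, then $\kappa\in K(d)\setminus K(d+1)$ for some $d$ with $m_0\leq d<m$. Proposition \ref{prop-key} then shows that $(x,y)\notin R_{d+1}$, although $R_m\subset R_{d+1}$.
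\end{proof}

\begin{proposition}\label{prop-diagonal}
The set $R$ is the diagonal of $\Xcal\times\Xcal$.
\end{proposition}

\begin{proof}
We first treat one well-chosen point. Let $Z\subset\Gamma_0\backslash D$ be as in Lemma \ref{lem-double}. The group $\Lambda$ is countable, and the fixed locus in $D$ of each of its nontrivial elements has measure zero. So we can choose $z_0\in D$ with trivial stabilizer in $\Lambda$, such that no point of $\Lambda z_0$ lies over $Z$. Put $x_0=[z_0,1]$. The stabilizer of $x_0$ in $H$ is trivial, and no point of $x_0H$ lies over $Z$.

Suppose that $(x_0,y_0)\in R$. By Lemma \ref{lem-double}, we have $y_0g\in x_0gK_0$ for every $g\in H$. Taking $g=1$, we can write $y_0=x_0\kappa$ with $\kappa\in K_0$. Since $x_0$ has trivial stabilizer, it follows that $\kappa g\in gK_0$ for every $g\in H$. By \eqref{eq-core}, we get $\kappa=1$ and $y_0=x_0$.

Now let $(x,y)\in R$ be arbitrary. By Lemma \ref{lem-minimal}, there is a sequence $g_j\in H$ with $xg_j\to x_0$. After passing to a subsequence, $yg_j$ converges to a point $y_0$. As $R$ is closed and $H$-stable, $(x_0,y_0)$ lies in $R$, so $y_0=x_0$. Since $\Delta$ is open in $R_0$, we have $(xg_j,yg_j)\in\Delta$ for some $j$. Lemma \ref{lem-Delta} now gives $yg_j\in xg_jK(m)$ for all $m\geq m_0$. The compact groups $K(m)$ decrease to $\{1\}$, so $yg_j=xg_j$, that is, $x=y$.
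\end{proof}

\subsection{Separation at finite level}

\begin{theorem}\label{thm-tower}
Let $f\colon D\to Y$ be primitive, and let $\Gamma(m)$ and $S_m$ be attached to $\Gamma_0=\Phi(f)$ as in section \ref{sec-tower}. For all sufficiently large $m$, the map $f_{S_m}$ induces a closed embedding
\[
\Gamma(m)\backslash D\longrightarrow Y^{S_m}.
\]
\end{theorem}

\begin{proof}
For $g\in T^m$, the map $x\mapsto f(xg)$ is invariant under $K(m)$. By \eqref{eq-translate}, the resulting maps on $\Xcal/K(m)=\Gamma(m)\backslash D$ are exactly the coordinates of $f_{S_m}$. So $f_{S_m}$ descends to this compact manifold. It is an immersion because $1\in S_m$.

By Lemma \ref{lem-Delta}, the sets $R_m\setminus\Delta$ are compact. They decrease with $m$, and their intersection is empty by Proposition \ref{prop-diagonal}. Hence $R_m\subset\Delta$ for all large $m$. For such an integer $m\geq m_0$, Lemma \ref{lem-Delta} shows that $(x,y)\in R_m$ implies $y\in xK(m)$. This is the injectivity of $f_{S_m}$ on $\Gamma(m)\backslash D$.
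\end{proof}

\section{Embedding results}

\subsection{Arbitrary maps}

\begin{theorem}\label{thm-general}
Let $f\colon D\to Y$ be a nondegenerate analytic map which is invariant under a congruence lattice. There are a finite set $S\subset\bG(F)$ and a torsion-free congruence lattice $\Gamma'$ such that $f_S$ induces a closed embedding $\Gamma'\backslash D\to Y^S$. If every finite place is isotropic, then $\Gamma'$ can be chosen inside any given adjoint congruence lattice.
\end{theorem}

\begin{proof}
By Proposition \ref{prop-primitive}, some $f_{S'}$ is primitive. Under the isotropy assumption, we can also place $\Phi(f_{S'})$ inside the given lattice. Apply Theorem \ref{thm-tower} to $f_{S'}$, and take $S=S'S_m$ and $\Gamma'=\Gamma(m)$ for $m$ large.
\end{proof}

When $G=\PU(n,1)$ and $f$ is holomorphic, this embedding is holomorphic. For example, if a compact congruence ball quotient maps onto a curve $C$, then a commensurable ball quotient is a subvariety of a power of $C$. Similarly, one may take for $Y$ any nonzero quotient of the Albanese variety.

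\subsection{Albanese maps}

Let $X$ be a closed Riemannian manifold. Its Albanese torus $\Alb(X)$ is the quotient of the dual of the space of harmonic one-forms by the image of $H_1(X,\ZZ)$. The Albanese map $X\to\Alb(X)$ is given by integration from a base point. Any map from $X$ to a real torus which pulls back invariant one-forms to harmonic forms factors through it, by an affine map. When $X$ is K\"ahler, this is the usual Albanese map.

\begin{corollary}\label{cor-alb}
Assume that some congruence lattice in $\bG(F)$ has positive first Betti number. Then there is a torsion-free congruence lattice $\Gamma'$ such that the Albanese map of $\Gamma'\backslash M$ is an embedding.
\end{corollary}

\begin{proof}
Let $\Gamma$ be a torsion-free congruence lattice with $b_1(\Gamma)>0$. The Albanese map of $X=\Gamma\backslash M$ gives a nonconstant real-analytic map $f\colon M\to\Alb(X)$. Theorem \ref{thm-general} provides an embedding $f_S\colon\Gamma'\backslash M\to\Alb(X)^S$. The elements of $S$ are isometries, so $f_S$ pulls back invariant one-forms to harmonic forms. Hence $f_S$ factors through the Albanese map of $\Gamma'\backslash M$, which is therefore an embedding.
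\end{proof}

The hypothesis holds for compact ball quotients of the simplest type by \cite{Kazhdan}. By \cite{Millson, MR}, it also holds for the closed real hyperbolic manifolds defined by quadratic forms over totally real fields.

\subsection{Proof of the main result}

In this final subsection, $\bG=\PU(h)$ is as in section \ref{sec-ball}, and we write $P=\PP(T\BB^n)$. Let $V$ be a finite-dimensional space of holomorphic one-forms on $\BB^n$ which generates the cotangent space at every point. Evaluation on tangent vectors defines a holomorphic map
\[
\phi_V\colon P\to\PP(V^*),
\]
where $\PP$ denotes the space of lines. We record two elementary properties of these maps.
\begin{itemize}
\item[(a)] If $V\subset V'$, then $\phi_V$ is the composition of $\phi_{V'}$ with a linear projection which is defined on its image.
\item[(b)] For $s\in G$, the map $\phi_{s^*V}$ identifies with $\phi_V\circ s$.
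\end{itemize}

\begin{theorem}\label{main-thm}
Let $n\geq2$ and let $\Gamma\subset\bG(F)$ be an adjoint congruence lattice. There is a torsion-free congruence lattice $\Gamma'\subset\Gamma$ such that the Albanese map of $X'=\Gamma'\backslash\BB^n$ is a closed embedding and the cotangent bundle of $X'$ is very ample.
\end{theorem}

\begin{proof}
We construct two primitive maps with the same group of symmetries, one on $P$ and one on $\BB^n$.

By Proposition \ref{prop-forms}, after shrinking $\Gamma$ we may assume that it is torsion-free and fixes a nonzero holomorphic one-form $\alpha$. Apply Lemma \ref{lem-immersion}, in case (S), to the Albanese map of $\Gamma\backslash\BB^n$. We find that finitely many translates of the $\Gamma$-invariant holomorphic one-forms span a space $V_1$ which contains $\alpha$ and generates the cotangent bundle of $\BB^n$. All forms in $V_1$ are invariant under a torsion-free congruence lattice $\Gamma_1$. The cotangent bundle of $\Gamma_1\backslash\BB^n$ is ample, because the holomorphic bisectional curvature is negative. Hence $\phi_{V_1}$ induces a finite map on $\Gamma_1\backslash P$, and in particular it is nondegenerate.

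We now apply Proposition \ref{prop-primitive} in case (P). It gives a finite set $S$ containing $1$, such that $(\phi_{V_1})_S$ is primitive and its group of symmetries is contained in $\Gamma$. Put
\[
V=\sum_{s\in S}s^*V_1.
\]
By (a) and (b), the map $(\phi_{V_1})_S$ factors through $\phi_V$. Therefore $\phi_V$ is an immersion, and $\Gamma_0=\Phi(\phi_V)$ is contained in $\Gamma$. Since $\phi_V$ is invariant under a congruence lattice, it is primitive.

We claim that $\Gamma_0$ fixes every element of $V$. Let $\gamma\in\Gamma_0$, and view one-forms as sections of $\Ocal(1)$ on $P$. The equality $\phi_V\circ\gamma=\phi_V$ means that there is a holomorphic function $c$ on $P$ with $\gamma^*\eta=c\eta$ for all $\eta\in V$. The nonzero form $\alpha\in V$ is fixed by $\gamma$, since $\gamma\in\Gamma$. Thus $c=1$, which proves the claim.

Put $X_0=\Gamma_0\backslash\BB^n$, and let $f\colon\BB^n\to\Alb(X_0)$ be the lift of the Albanese map. By the claim, $V\subset H^0(X_0,\Omega^1)$, so $f$ is a holomorphic immersion. An element of $\Phi(f)$ is then a biholomorphism of $\BB^n$ fixing all forms in $V$. Its action on $P$ preserves $\phi_V$, so it lies in $\Gamma_0$. Hence $f$ is also primitive, with $\Phi(f)=\Gamma_0$.

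Let $\Gamma(m)$ and $S_m$ be attached to $\Gamma_0$ as in section \ref{sec-tower}. By Theorem \ref{thm-tower}, we can choose $m$ so large that $f_{S_m}$ embeds $X'=\Gamma(m)\backslash\BB^n$ and $(\phi_V)_{S_m}$ embeds $\Gamma(m)\backslash P=\PP(TX')$. The first map is a holomorphic map to an abelian variety. It factors through the Albanese map of $X'$, which is thus a closed embedding. For the second map, note that $V'=H^0(X',\Omega^1)$ contains $s^*V$ for every $s\in S_m$, because these forms are pulled back by the coordinates of $f_{S_m}$. By (a) and (b), $(\phi_V)_{S_m}$ factors through $\phi_{V'}$. So $\phi_{V'}$ embeds $\PP(TX')$, which means that the cotangent bundle of $X'$ is very ample. The lattice $\Gamma'=\Gamma(m)$ has all the required properties.
\end{proof}

\end{document}
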